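\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hX}{\hat{X}}
\newcommand{\hN}{\hat{N}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\p}{\partial}

\begin{document}

\title[Finite coverings and the $\ZZ_2$-valued index]{An exchange formula for finite coverings and the $\ZZ_2$-valued index of hyperbolic manifolds}
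\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study secondary invariants of the finite coverings of a closed hyperbolic $n$-manifold $M$ with cubulated fundamental group. If $M$ is stably framed, we prove that every element of the stable stem $\pi_n^s$ is represented by a connected finite covering of $M$. If $M$ is spin and $n\equiv1,2$ modulo 8, then the $\ZZ_2$-valued index of the Dirac operator is non-zero on some finite covering. We also show that a spin or string bordism class contains a closed hyperbolic manifold if and only if it has finite order. The main tool is a cut-and-paste formula, in which the two halves of a manifold cut along a fold are exchanged inside a covering of $M$. It also extends the virtual 1-domination theorem of Liu and Sun to all dimensions.
\end{abstract}

\maketitle

%------------------------------------------------------------
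\section{Introduction}

Atiyah and Singer, \cite{AS}, associated a secondary index to the Dirac operator $D$ on a closed spin manifold $M$ of dimension $n\equiv1,2$ modulo 8. It is given by
\begin{equation}\label{E:alpha}
 \alpha(M)\ := \ \begin{cases}\dim\ker D\quad\ \text{mod } 2,& n=8k+1,\\
 \dim\ker D^+\ \ \text{mod } 2,& n=8k+2.\end{cases}
\end{equation}
In the second case $D^+$ is odd symmetric and $\alpha(M)$ is its $\tau$-index in the sense of \cite{BSY}. This invariant is not determined by characteristic classes, since it can be non-zero on a homotopy sphere, \cite{Hitchin}. A finer invariant of the same nature is the class of a stably framed manifold in the stable stem $\pi_n^s$. Such invariants are natural for closed hyperbolic manifolds, because the rational Pontryagin classes of these manifolds vanish and each of them has a stably parallelizable finite covering, \cite{Sullivan}.

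Recent work on hyperbolic manifolds of high dimension concerns primary invariants. Bustamante, Reyes, and Riolo, \cite{BRR}, constructed examples with many non-trivial characteristic classes. Chen, \cite{Chen}, found examples with a non-zero Stiefel--Whitney number in the dimensions $n\ge4$, $n\not\equiv3$ modulo 4. He asked which bordism classes contain hyperbolic manifolds, and posed the same question for the higher analogs of oriented bordism. For the Dirac operator, Ratcliffe, Ruberman, and Tschantz, \cite{RRT}, detected harmonic spinors on the Davis 4-manifold by an equivariant index. Connected sums with exotic spheres give negatively curved manifolds with $\alpha\ne0$, cf.\ \cite{FJ}, but this operation destroys the hyperbolic metric. We know of no earlier example of a closed hyperbolic manifold of dimension $n>2$ with $\alpha\neq0$.

In this paper we show that secondary invariants can be prescribed within the finite coverings of a single manifold. We also answer Chen's question for framed, spin, and string bordism.

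We now describe the results more precisely.

Let $M$ be a closed connected oriented negatively curved manifold of dimension $n\ge2$. Assume that $\pi_1(M)$ is {\em cubulated}, i.e., acts properly and cocompactly on a CAT(0) cube complex. This holds for all closed hyperbolic 3-manifolds and for all closed arithmetic hyperbolic manifolds of simplest type, \cite{BW}. If $M$ is stably framed and its coverings carry the lifted framing, then Theorem~\ref{T:framed} states that
\begin{equation}\label{E:Iframed}
 \big\{\,[M']:\ M'\to M \text{ is a connected finite covering}\,\big\}\ = \ \pi_n^s.
\end{equation}
For example, $M$ has a covering of Kervaire invariant one whenever $\pi_n^s$ contains such an element. If $M$ is only spin and $n\equiv1,2$ modulo 8, the same theorem gives a connected finite covering with
\begin{equation}\label{E:Ialpha}
 \alpha(M')\ = \ 1.
\end{equation}
Every Riemannian metric on $M'$ then has a non-zero harmonic spinor.

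We deduce \eqref{E:Iframed} and \eqref{E:Ialpha} from Theorem~\ref{T:degree}: every closed connected oriented stably parallelizable $n$-manifold $X$ receives a map of degree {\em one} from a finite covering of $M$. For hyperbolic 3-manifolds this is due to Liu and Sun, \cite{LS}. In dimension 4, Gaifullin, \cite{Gaifullin}, obtained maps of non-zero degree for manifolds commensurable with compact right-angled reflection orbifolds. The exact value of the degree is essential for us, since a map of even degree loses all information modulo 2.

The method resembles the splitting theorem of Braverman, Haj Saeedi Sadegh, and Yan, \cite{BSY}. They cut a manifold along a hypersurface whose two sides are interchanged by an involution. The two halves cancel in the usual index, while the secondary index can be read off from one half. We work with a fold map $X\to\RR^n$. The fold divides $X$ into halves $X_1$ and $X_2$, which cancel in the degree of the map and are interchanged near the fold by an involution. We construct a covering $M_2$ of $M$ which contains a pull-back of $X_2$. The involution allows us to remove this piece and to insert the pull-back of $X_1$. The result is another covering $M_1$, and in a suitable bordism group
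\begin{equation}\label{E:Iexchange}
 [M_1]\ - \ [M_2]\ = \ [X],
\end{equation}
cf.\ Theorem~\ref{T:exchange}. This should be compared with the relative index theorem of Gromov and Lawson, \cite{GL}. We use none of the analytic results of \cite{BSY}. The main difficulty is that $X_2$ is immersed rather than embedded, so that the existence of $M_2$ is not obvious. We overcome it in Theorem~\ref{T:walls}, by constructing a map of degree one to the sphere under which all the walls of an auxiliary cube complex have small images.

The construction is equivariant with respect to finite groups. This leads to Theorem~\ref{T:bordism}: for every tangential structure, a bordism class of finite order and even Euler characteristic contains a closed, possibly disconnected, hyperbolic manifold. For spin and string bordism, finite order is both necessary and sufficient.

%------------------------------------------------------------
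\section{Cubulated groups and Coxeter groups}\label{S:groups}

This section fixes the notation and collects the facts from geometric group theory which we need.

\subsection{The setting}\label{SS:setting}
Let $\tM$ be a complete simply connected oriented manifold of negative sectional curvature and dimension $n\ge2$. Let $\Gamma$ be a discrete cocompact group of isometries of $\tM$ which also acts properly and cocompactly on a CAT(0) cube complex $C$. We fix a point $o\in\tM$ and a finite subgroup $G\subset\Gamma$ which fixes $o$. For \eqref{E:Iframed} and \eqref{E:Ialpha} only the case $G=1$ is needed.

The group $G$ acts orthogonally on $V:=T_o\tM$ and on the round sphere $S^V:=V\cup\{\infty\}$. For $x\ne o$ we denote by $\nu(x)\in V$ the unit vector pointing to $x$.

By \cite{Agol} and \cite{HW}, the group $\Gamma$ is virtually torsion-free and its quasiconvex subgroups are {\em separable}, i.e., closed in the profinite topology. By \cite[Corollary~2.7]{Min06}, the double cosets $HgK$ of quasiconvex subgroups are also separable. We fix a torsion-free orientation-preserving normal subgroup $\Gamma_0\subset\Gamma$ of finite index and set $M_0:=\tM/\Gamma_0$. A {\em $G$-covering} of a $G$-space is a finite covering together with a lift of the action.

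\subsection{Intersections of cosets}
The next lemma is a form of the Wilson--Zalesskii property. That this property follows from double coset separability is due to Minasyan, \cite{Min23}.

\begin{lemma}\label{L:cosets}
Let $H_1,\dots,H_s\subset\Gamma$ be quasiconvex. If $\bigcap_iH_ig_i=\emptyset$, then $\bigcap_i\Lambda H_ig_i=\emptyset$ for some normal subgroup $\Lambda\subset\Gamma$ of finite index.
\end{lemma}

\begin{proof}
We take closures in the profinite completion of $\Gamma$. By double coset separability, two disjoint cosets of quasiconvex subgroups have disjoint closures.

Let $H,K$ be quasiconvex and let $F\supset H\cap K$ have finite index in $\Gamma$. For $h\in H\setminus F$ the coset $(H\cap F)h$ misses $K$. Hence, $\overline H\cap\overline K\subset\overline F$. Since $F$ is arbitrary, $\overline H\cap\overline K=\overline{H\cap K}$. Thus closure commutes with the intersection of two cosets. As $H\cap K$ is quasiconvex, induction gives $\bigcap_i\overline{H_ig_i}=\emptyset$. The lemma follows by compactness.
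\end{proof}

\subsection{The cube complexes of a Coxeter group}\label{SS:coxeter}
Let $L$ be a $G$-invariant flag triangulation of the unit sphere of $V$ by geodesic simplices. Such triangulations of arbitrarily small mesh are obtained from the iterated barycentric subdivisions of the boundary of an invariant polytope. Let $L^0$ be the set of vertices, let $d_L$ be the edge distance on $L^0$, and put $\st(v):=\{w:d_L(v,w)\le1\}$.

The right-angled Coxeter group $W$ is generated by involutions $s_v$, $v\in L^0$, where $s_v$ and $s_w$ commute if $v$ and $w$ are adjacent. For $I\subset L^0$ let $W_I$ be the subgroup generated by the $s_v$ with $v\in I$, and let $\rho_I:W\to W_I$ be the retraction which kills the other generators. An element of $W$ is called {\em local} if it belongs to some $W_{\st(v)}$.

Let $S$ be a finite right $W$-set on which $W_\sigma$ acts freely for every simplex $\sigma$. We denote by $Y(S)$ the cube complex with vertex set $S$ which has one cube, with {\em directions} $\sigma$, for each orbit of $W_\sigma$. A map of such $W$-sets induces a covering map. For the abelianization $S=\ZZ_2^{L^0}$ of $W$ we obtain
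\begin{equation}\label{E:RL}
 R_L\ := \ \big\{\,y\in[0,1]^{L^0}:\ \{v:0<y_v<1\}\text{ is empty or spans a simplex}\,\big\}.
\end{equation}
This is a closed connected orientable $n$-manifold, cf.\ \cite{Davis}.

A {\em $v$-wall} of $Y(S)$ is the union of the cubes whose directions belong to $\st(v)$ and whose vertices belong to a given orbit of $W_{\st(v)}$. Walls are connected. Every vertex, and every cube having $v$ among its directions, lies in exactly one $v$-wall.

%------------------------------------------------------------
\section{Fold maps}\label{S:folds}

Here we construct the hypersurface along which a manifold will be cut.

\subsection{Equivariant fold maps}\label{SS:X}
Let $X$ be a closed connected $n$-manifold and let $\hX\to X$ be a principal $G$-bundle. We assume that
\begin{equation}\label{E:stablyflat}
 TX\ \text{ is stably isomorphic to }\ \VV:=\hX\times_GV.
\end{equation}
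For $G=1$ this says that $X$ is stably parallelizable. A smooth map of $n$-manifolds is a {\em fold map} if near every critical point it has the form $(x,t)\mapsto(x,t^2)$ in suitable coordinates.

\begin{lemma}\label{L:fold}
There exists a $G$-equivariant fold map $\phi:\hX\to V$.
\end{lemma}

For $G=1$ this is a theorem of Eliashberg, \cite{El}. We include a proof, which uses the pleating argument of Po\'enaru, \cite{Po}.

\begin{proof}
The complement $U$ of a point of $X$ has homotopy dimension less than $n$. Hence, over $U$ the stable isomorphism \eqref{E:stablyflat} is homotopic to an isomorphism $TU\cong\VV|_U$. We apply the theorem of Gromov and Phillips, \cite{Ph}, on maps of open manifolds transverse to a foliation, to the horizontal foliation of $\VV$. It shows that this isomorphism is homotopic to the differential of an equivariant immersion $\hX|_U\to V$.

Trivialize $\hX$ over a ball around the removed point. We obtain an immersion of a collar $S^{n-1}\times\RR$ of the boundary of this ball into $V\cong\RR^n$, which we may take to preserve orientation. Its Jacobian matrix defines an element of $\pi_{n-1}SO(n)$, which is stably trivial by \eqref{E:stablyflat}.

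Call an immersion of the collar {\em fillable} if its germ along $S^{n-1}\times0$ extends to a fold map of a ball attached on one side. The side is irrelevant, because one can insert an additional fold. Suppose that $\iota_0$ is fillable and $\iota_1$ is $C^1$-close to it. Then there is an immersion equal to $\iota_1$ near $S^{n-1}\times0$ and to $\iota_0$ near $S^{n-1}\times\{-1\}$. Using two folds we return along $\iota_0$ to $S^{n-1}\times0$ and attach the filling of $\iota_0$. Thus fillability is invariant under regular homotopy. By the Smale--Hirsch theorem, cf.\ \cite{Gromov}, it depends only on the class in $\pi_{n-1}SO(n)$.

The class $0$ is fillable. For any classes $a,b$ the Smale--Hirsch theorem gives an immersion of a ball with two holes whose boundary spheres have the classes $a$, $b$, $a+b$. If two of them are fillable, so is the third. Hence, the fillable classes form a subgroup. The composition of the inversion in $S^{n-1}$ with a reflection is fillable from the outside. Up to sign, its class is the clutching class of $TS^n$, which generates the kernel of $\pi_{n-1}SO(n)\to\pi_{n-1}SO$. So our immersion is fillable, and we extend the filling equivariantly.
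\end{proof}

\subsection{Cutting along the fold}\label{SS:cutting}
The critical set of $\phi$ is the preimage $\hN$ of a non-empty closed hypersurface $N\subset X$. An isomorphism $\det TX\cong\det\VV$ gives a sign to the Jacobian of $\phi$, and this sign changes across $N$. Thus
\[
 X\ = \ X_1\sqcup_NX_2,
\]
where the Jacobian is non-negative on $X_1$ and non-positive on $X_2$. A neighborhood of $N$ can be identified with $N\times(-1,1)$ so that
\begin{equation}\label{E:normalform}
 \phi(x,t)\ = \ \iota(x,t^2),
\end{equation}
where $\iota:\hN\times(-1,1)\to V$ is an equivariant immersion. The involution $\theta(x,t)=(x,-t)$ interchanges the two sides of $N$ and preserves $\phi$.

We use $s=t^2$ as the collar coordinate on $X_j$ and set $X_j':=X_j\cup\big(N\times(-1,0]\big)$. Hats will denote the induced $G$-bundles. By \eqref{E:normalform}, $\phi$ and $\iota$ define equivariant local diffeomorphisms
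\[
 \phi_j:\,\hX_j'\ \to\ V,\qquad j=1,2,
\]
which {\em coincide on the common collar} $\hN\times(-1,1)$. We denote by $\kappa_j:\hX_j'\to\hX_j\subset\hX$ the retraction which projects $\hN\times(-1,0]$ to $\hN$.

%------------------------------------------------------------
\section{A map to the sphere with small walls}\label{S:walls}

In this section we construct the map along which the halves of $X$ will be pulled back.

\subsection{The statement}
A {\em collapse map} from a $G$-covering of $M_0$ to $S^V$ is a $G$-map which sends an invariant open ball onto $V$ by an orientation-preserving diffeomorphism and sends its complement to $\infty$.

\begin{theorem}\label{T:walls}
For every $\epsilon>0$ there exist a triangulation $L$, a finite quotient $Q$ of $W$ such that $Y:=Y(Q)$ is a $G$-covering of $R_L$, a connected $G$-covering $\hM\to M_0$, and $G$-maps
\[
 \hM\ \overset{\hat y}{\longrightarrow}\ Y\ \overset{p}{\longrightarrow}\ S^V
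\]
with the following properties:
\begin{enumerate}
\item[(i)] the image of each wall of $Y$ has diameter less than $\epsilon$;
\item[(ii)] $p^{-1}(0)$ is a single point;
\item[(iii)] $p\circ\hat y$ is $G$-homotopic to a collapse map.
\end{enumerate}
\end{theorem}

We first map a covering of $M_0$ to $R_L$, then construct $Q$, and finally define $p$.

\subsection{Small half-spaces}
Fix a continuous $\Gamma$-equivariant map $\psi:\tM\to C$. It is a quasi-isometry, so it identifies the ideal boundaries and its image is $r$-dense for some $r$. For a half-space $\hh$ of $C$ let $\chi_\hh:C\to[0,1]$ be affine on cubes, equal to 1 at the vertices of $\hh$, and equal to 0 at the other vertices. Set $f_\hh:=\chi_\hh\circ\psi$, and let $\hh^+\subset\tM$ be the preimage of the closed $r$-neighborhood of $\{\chi_\hh>0\}$. For $u\in L^0$ let $U_u$ be the set of $x\neq o$ such that $\nu(x)$ lies in the open star of $u$.

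\begin{lemma}\label{L:halfspaces}
For every $\xi\in\p\tM$ there exist $u\in L^0$ and a half-space $\hh$ such that $\hh^+\subset U_u$ and $f_\hh=1$ near $\xi$.
\end{lemma}

\begin{proof}
Choose $u$ whose open star contains the direction of $\xi$. Let $\gamma_ko$, $\gamma_k\in\Gamma$, tend to $\xi$ at a bounded distance from the ray $[o,\xi)$. After passing to a subsequence, $\gamma_k^{-1}\xi\to a$ and $\gamma_k^{-1}o\to b$ with $a\ne b$, and $\gamma_k^{-1}\to b$ uniformly on $\tM\setminus U_u$.

Join $b$ to $a$ by a geodesic line in the 1-skeleton of $C$. A hyperplane having $a$ as a limit point is convex, so it eventually stays within a uniform distance of this line. Since $C$ is uniformly locally finite, there are only finitely many such hyperplanes. The same holds for $b$. The line crosses infinitely many hyperplanes, each of them once. Choose one which has neither $a$ nor $b$ as a limit point, and let $\hh$ be its side containing $a$. Then $f_\hh=1$ near $a$, and $\hh^+$ misses a neighborhood of $b$. For large $k$ the half-space $\gamma_k\hh$ has the required properties.
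\end{proof}

\subsection{A map to the manifold $R_L$}
The use of a fine triangulation of the visual sphere and of the manifold $R_L$ goes back to Gaifullin, \cite{Gaifullin}, who treated reflection groups.

\begin{lemma}\label{L:toRL}
There exist a connected $G$-covering $M'\to M_0$, a closed ball $B\subset\tM$ centered at $o$ which embeds equivariantly in $M'$, and a $G$-map $y:M'\to R_L$ such that
\begin{enumerate}
\item[(i)] $y^{-1}(0)$ lies in the interior of $B$;
\item[(ii)] if $x\in B$ and $y_u(x)>0$, then $x\in U_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:halfspaces} and compactness, there are a ball $B$ and a finite $G$-invariant set of half-spaces $\hh_i$ such that each $\hh_i^+$ lies in some $U_u$, and the functions $f_i:=f_{\hh_i}$ satisfy $\max_if_i=1$ outside the interior of $B$. Since $f_i(o)=0$, the hyperplanes $h_i$ bounding the $\hh_i$ are distinct. Let $C_0$ be a finite connected subcomplex which contains $\psi(B)$ and meets every $h_i$.

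The stabilizer of $h_i$ acts cocompactly on it and is therefore quasiconvex. The set of $\gamma$ for which $\gamma h_i$ crosses $h_j$ is a finite union of double cosets of these stabilizers. By separability, $\Gamma$ has a normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index such that $B$ embeds in $\tM/\Gamma_1$ and, for all $\gamma\in\Gamma_1$ and all $i,j$,
\begin{enumerate}
\item[(a)] if $\gamma h_i$ meets $C_0$, then $\gamma h_i=h_i$;
\item[(b)] if $\gamma h_i$ crosses $h_j$, then $h_i$ crosses $h_j$.
\end{enumerate}
By (b) with $i=j$, the hyperplanes in $\Gamma_1h_i$ are pairwise disjoint. Let $T_i$ be the dual tree and let $\pi_i:C\to T_i$ be the projection. By (a), $\pi_i(C_0)$ is the edge dual to $h_i$, and $t_i:=\pi_i\psi(o)$ is an end of this edge. Hence,
\begin{equation}\label{E:dist}
 \dist\big(\pi_i\psi(x),t_i\big)\ \ge\ f_i(x),\qquad\text{with equality for }x\in B.
\end{equation}
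The stabilizer $H_i\subset\Gamma_1$ of $t_i$ acts cocompactly on the convex subcomplex $\pi_i^{-1}(t_i)$, so it is quasiconvex.

Let $\Pi$ be the set of vertices $c\in C$ with $\pi_i(c)=t_i$ for all $i$. Choose a representative $c$ in each of the finitely many $\Gamma_1$-orbits of vertices, taking $c\in\Pi$ whenever possible. The set $F_i(c):=\{\gamma\in\Gamma_1:\pi_i(\gamma c)=t_i\}$ is empty or a right coset of $H_i$. If $c\notin\Pi$, then $\bigcap_iF_i(c)=\emptyset$. By Lemma~\ref{L:cosets}, $\Gamma$ has a normal subgroup $\Lambda\subset\Gamma_1$ of finite index with $\bigcap_i\Lambda F_i(c)=\emptyset$ for all these $c$. We may assume that $\Lambda$ preserves the bipartition of each $T_i$. Set
\[
 \Gamma'\ := \ \bigcap_i\Lambda H_i,\qquad M'\ := \ \tM/\Gamma'.
\]
The group $G$ normalizes $\Gamma'$, and $\Gamma't_i=\Lambda t_i$.

Suppose that $c$ is a representative, $\gamma\in\Gamma_1$, and $\pi_i(\gamma c)\in\Lambda t_i$ for all $i$. Then $\gamma\in\bigcap_i\Lambda F_i(c)$. This forces $c\in\Pi$, so that $F_i(c)=H_i$ and $\gamma\in\Gamma'$. Thus, for every vertex $c'$ of $C$,
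\begin{equation}\label{E:onechamber}
 \pi_i(c')\in\Lambda t_i\ \text{ for all }i\qquad\Longrightarrow\qquad c'\in\Gamma'\Pi.
\end{equation}
Define functions on $M'$ by
\[
 f_i'(x):=\min\big\{1,\dist(\pi_i\psi(x),\Lambda t_i)\big\},\qquad
 y_u:=\max\big\{f_i':\ \hh_i^+\subset U_u\big\},
\]
where $\max\emptyset=0$. The map $y=(y_u)$ is $G$-equivariant.

If $f_i'(x)$ and $f_j'(x)$ both belong to $(0,1)$, then some $\Gamma_1$-translates of $h_i$ and $h_j$ cross or coincide. By (a) and (b), so do $h_i$ and $h_j$, and hence $\hh_i^+\cap\hh_j^+\ne\emptyset$. It follows that the vertices $u$ with $0<y_u(x)<1$ are pairwise adjacent. Since $L$ is flag, $y(x)\in R_L$.

The points of $\Lambda t_i$ are at even distances from each other. So \eqref{E:dist} gives $f_i'=f_i$ on $B$, which proves (ii). Finally, let $y(x)=0$. Then each $\pi_i$ maps the smallest cube containing $\psi(x)$ to a point of $\Lambda t_i$. By \eqref{E:onechamber}, after translating $x$ by $\Gamma'$ we have $\pi_i\psi(x)=t_i$ for all $i$. By \eqref{E:dist} all $f_i(x)$ vanish, which proves (i).
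\end{proof}

\subsection{A finite quotient of the Coxeter group}
The following lemma is related to the coset acyclicity of Otto, \cite{Otto}, and uses retractions in the spirit of Januszkiewicz and \'Swi\k{a}tkowski, \cite{JS}. It is important that the bound in it does not depend on $L$.

\begin{lemma}\label{L:quotient}
For every $k\ge1$ there is a $G$-invariant normal subgroup $K\subset[W,W]$ of finite index in $W$ with the following property. Let $l\le k$ and $g_i\in W_{\st(v_i)}$, $1\le i\le l$. If
\[
 g_1\cdots g_l\in K\qquad\text{and}\qquad g_1\cdots g_i\notin K\quad\text{for }0<i<l,
\]
then $d_L(v_1,v_l)\le4k$.
\end{lemma}

\begin{proof}
Call a pair $J,J'\subset L^0$ {\em remote} if $d_L(v,v')\ge3$ for all $v\in J$, $v'\in J'$. Empty sets are allowed. No star meets both sets of a remote pair.

We define subgroups $K_j$ inductively, starting with $K_1=[W,W]$. Put $Q_j=W/K_j$. For a remote pair let
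\[
 \Phi_j^{J,J'}:\,W\ \to\ W_{J\cup J'}=W_J*W_{J'}\ \to\ Q_j*Q_j
\]
be $\rho_{J\cup J'}$ followed by the natural map. Since $Q_j*Q_j$ is finitely generated and residually finite, it has a characteristic subgroup $F_j$ of finite index which contains no non-trivial element of syllable length at most $k$. Let $K_{j+1}$ be the intersection of the preimages of $F_j$ under all the $\Phi_j^{J,J'}$. These subgroups are normal, $G$-invariant, and of finite index. The pair $(L^0,\emptyset)$ shows that $K_{j+1}\subset K_j$. From $\Phi_j^{J,J'}\rho_I=\Phi_j^{J\cap I,J'\cap I}$ we get $\rho_I(K_j)\subset K_j$ for all $I$ and $j$.

We prove two statements for $1\le j\le k$.
\begin{enumerate}
\item[$(A_j)$] If a product of at most $j$ local elements belongs to $K_j$, it belongs to $K_{j+1}$.
\item[$(B_j)$] Let $J,J'$ be remote. Consider a word whose letters are local elements of $W_J$ or of $W_{J'}$, with at most $j$ letters of each kind. If it is trivial in $Q_j*Q_j$, it is trivial in $Q_{j+1}*Q_{j+1}$.
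\end{enumerate}
First, $(A_j)$ implies $(B_j)$. Indeed, by the normal form theorem for free products, some maximal block of letters of one kind is trivial in $Q_j$. By $(A_j)$ it is trivial in $Q_{j+1}$. We delete it and repeat.

Next we prove $(A_j)$, assuming $(B_{j-1})$ if $j>1$. Let $g\in K_j$ be a product of at most $j$ local elements and let $J,J'$ be remote. The retraction $\rho_{J\cup J'}$ sends each factor to a local element of $W_J$ or of $W_{J'}$. If only one kind occurs, then $\Phi_j^{J,J'}(g)=1$ because $\rho_{J\cup J'}(g)\in K_j$. Otherwise $j>1$ and there are at most $j-1$ letters of each kind. The element $\Phi_{j-1}^{J,J'}(g)\in F_{j-1}$ has length at most $k$, so it is trivial. Then $\Phi_j^{J,J'}(g)=1$ by $(B_{j-1})$. Hence, $g\in K_{j+1}$.

Set $K:=K_{k+1}$ and $Q:=W/K$. Suppose that the $g_i$ are as in the lemma and $d_L(v_1,v_l)>4k$. Join two of the $v_i$ if their distance is at most 4. Then $v_1$ and $v_l$ lie in different components of the resulting graph. Let $J$ be the union of the stars of the $v_i$ in the component of $v_1$, and let $J'$ be the union of the stars of the other $v_i$. This pair is remote. As above, $\Phi_k^{J,J'}(g_1\cdots g_l)=1$, so by $(B_k)$ the word $g_1\cdots g_l$ is trivial in $Q*Q$.

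Its initial products $w_i$, $0<i<l$, are non-trivial in $Q*Q$, since they are non-trivial in $Q$. Multiplying a non-trivial element on the right by one letter does not change the factor in which its normal form begins, unless the product is trivial. So all the $w_i$ begin in the same factor. But $w_1=g_1$ lies in the first factor and $w_{l-1}=g_l^{-1}$ lies in the second. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:walls}}
Define $c:V\to S^V$ by $c(z)=z/(1-2|z|)$ for $|z|<1/2$ and $c(z)=\infty$ otherwise. Choose $m\ge3$ so that $c$ sends sets of diameter at most $2/m$ to sets of diameter less than $\epsilon$. Put $k=2m+1$ and take $L$ with simplices of diameter less than $1/(4km)$. Let $Q=W/K$ be given by Lemma~\ref{L:quotient}.

For $q\in Q$ let $\ell(q)$ be the least number of local elements whose product represents $q$. If $1\le\ell(q)\le m$, let $I(q)$ be the set of $v\in L^0$ such that some shortest product begins with an element of $W_{\st(v)}$. Let $e(q)\in V$ be the mean of the unit vectors $v\in I(q)$, and set
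\[
 P(q)\ := \ \frac{\ell(q)}m\,e(q),\qquad P(1)\ := \ 0.
\]
Suppose that $q'=qg$ with $g$ local, possibly trivial. Then $|\ell(q)-\ell(q')|\le1$. Assume that both lengths lie in $[1,m]$, and take shortest products $q=g_1\cdots g_a$ and $q'=g_1'\cdots g_b'$. The word $g_1\cdots g_a\,g\,(g_b')^{-1}\cdots(g_1')^{-1}$ satisfies the hypotheses of Lemma~\ref{L:quotient}. Therefore,
\begin{equation}\label{E:close}
 |v-v'|\ \le\ 1/m\qquad\text{for all }v\in I(q),\ v'\in I(q').
\end{equation}
It follows that $|P(q)-P(q')|\le2/m$. The last inequality also holds if $q$ or $q'$ equals 1.

Let $Y'\subset Y$ be the union of the cubes all of whose vertices satisfy $\ell\le m$. Extend $P$ to $Y'$ so that it is affine in each coordinate of each cube. Two vertices of a cube, or of a wall, differ by a local element. So, by \eqref{E:close}, the vectors $e(q)$ at the vertices $q\ne1$ of a cube of $Y'$ are all within $1/m$ of one unit vector. This has two consequences. First, $P$ vanishes only at the vertex $1$. Second, $|P|>1/2$ on every cube all of whose vertices have $\ell=m$, and in particular on the frontier of $Y'$.

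Hence, we obtain a continuous $G$-map by setting $p=c\circ P$ on $Y'$ and $p=\infty$ elsewhere. It satisfies (ii). If a wall lies in $Y'$, its image under $P$ has diameter at most $2/m$. If it does not, all its vertices have $\ell\ge m$ and $p=\infty$ on it. This proves (i).

Let $M'$, $B$, and $y$ be as in Lemma~\ref{L:toRL}. Let $\hM$ be the component of $M'\times_{R_L}Y$ through the $G$-fixed point $(o,1)$, let $\hat y$ be its projection to $Y$, and put $\hat p=p\circ\hat y$. We identify $B$ with its lift through $(o,1)$. If $x\in B$ and $\nu(x)$ lies in a simplex $\sigma$, then $\hat y(x)$ lies in the cube at the vertex 1 with directions $\sigma$. Thus $\hat p^{-1}(0)$ lies in the interior of $B$, and $\hat p(B)\subset V$. Moreover, $v\in I(s_v)$ for $v\in\sigma$, so \eqref{E:close} implies
\begin{equation}\label{E:outward}
 \langle\hat p(x),\nu(x)\rangle\ > \ 0,\qquad x\in\p B.
\end{equation}

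Let $\lambda:\hM\to[1,\infty]$ be a continuous function, radial and finite in the interior of $B$ and infinite elsewhere, such that $\lambda\exp_o^{-1}$ is a collapse map. The maps $(1-t+t/\lambda)^{-1}\hat p$ join $\hat p$ to $\lambda\hat p$. The maps $\lambda\big((1-t)\hat p+t\exp_o^{-1}\big)$, extended by $\infty$ outside $B$, are continuous by \eqref{E:outward}. They join $\lambda\hat p$ to the collapse map. This proves (iii). \hfill$\square$

%------------------------------------------------------------
\section{The Exchange Theorem}\label{S:exchange}

We now combine the two preceding sections to obtain the formula \eqref{E:Iexchange}.

\subsection{Normal bordism}
Let $\xi$ be a vector bundle of rank $n$ over a space $Z$. We denote by $\Omega(Z;\xi)$ the bordism group of closed $n$-manifolds $\Sigma$ equipped with a map $f:\Sigma\to Z$ and a stable isomorphism $T\Sigma\cong f^*\xi$. It is the group $\pi_0$ of the Thom spectrum $Z^{-\xi}$. The negative of a class is represented by the same $\Sigma$ and $f$ with the opposite stable isomorphism.

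\begin{theorem}\label{T:exchange}
Let $M_0$ be as in Section~\ref{SS:setting} and let $X$ be as in Section~\ref{SS:X}. There exist $G$-coverings $M_1,M_2\to M_0$, possibly disconnected, and $G$-maps $f_j:M_j\to\hX$ with the following properties.
\begin{enumerate}
\item[(i)] If $G=1$ and $X$ is oriented, then $f_1$ has degree one on some component of $M_1$.
\item[(ii)] Suppose that the bundles induced by $TM_0$ and $\VV$ on $Z:=(M_0\times\hX)/G$ are stably isomorphic. Then, for suitable stable isomorphisms $T(M_j/G)\cong f_j^*TX$,
\begin{equation}\label{E:exchange}
 [M_1/G]\ - \ [M_2/G]\ = \ [X]\qquad\text{in}\quad\Omega(X;TX).
\end{equation}
\end{enumerate}
\end{theorem}

Note that $G$ acts freely on $M_j$, because it acts freely on $\hX$. The remaining subsections contain the proof.

\subsection{The pull-backs of the two halves}
We use the notation of Section~\ref{SS:cutting}. In the situation of (i), we let $X_1$ be the half on which $\phi$ preserves orientation, and we translate $\phi$ so that $\phi(x_0)=0$ for some interior point $x_0\in X_1$.

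The set $\Delta:=\hX_2\cup\big(\hN\times[-1/2,0]\big)$ is compact. Choose $\epsilon>0$ so that each $x\in\Delta$ has a neighborhood which $\phi_2$ maps homeomorphically onto the $\epsilon$-ball around $\phi_2(x)$ in $S^V$, and so that all these neighborhoods lie in one compact subset of $\hX_2'$. Apply Theorem~\ref{T:walls} with this $\epsilon$. For $A\subset\hX_j'$ set
\[
 E(A)\ := \ \big\{(y,x)\in Y\times A:\ p(y)=\phi_j(x)\big\}.
\]
The projection $E(\hX_j')\to Y$ is a local homeomorphism of Hausdorff spaces. Hence, two of its sections over a connected set coincide as soon as they agree at one point.

\subsection{Completion to a covering}
The next lemma adapts the canonical completion and retraction of Haglund and Wise, \cite{HW}.

\begin{lemma}\label{L:completion}
There exist a $G$-covering $Y_2\to Y$, an equivariant embedding $E(\Delta)\subset Y_2$ over $Y$, and a $G$-map $r:Y_2\to\hX_2'$ which extends the projection $E(\Delta)\to\Delta$.
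\end{lemma}

\begin{proof}
A {\em $v$-sheet} is a section of $E(\hX_2')$ over a $v$-wall which meets $E(\Delta)$. By Theorem~\ref{T:walls}(i) and the choice of $\epsilon$, every point of $E(\Delta)$ over a $v$-wall lies on a $v$-sheet, and there are only finitely many sheets. Let $S$ be the finite set of their values at the vertices of $Y$.

Call $v$ {\em active} at $z\in S$ if $z$ lies on a $v$-sheet. In this case let $zs_v$ be the other end of the edge with direction $v$ which issues from $z$ in this sheet. Otherwise set $zs_v=z$. Then each $s_v$ is an involution of $S$.

Let $v,w$ be adjacent and let $v$ be active at $z$. A $w$-sheet through one end of the edge from $z$ to $zs_v$ contains the whole edge, because $v\in\st(w)$. So $w$ is active at $z$ if and only if it is active at $zs_v$. If both $v$ and $w$ are active at $z$, then $zs_vs_w$ and $zs_ws_v$ are both equal to the opposite corner of the lifted square. If one of them is not active, it fixes both $z$ and its image under the other. Thus $s_v$ and $s_w$ commute, and $S$ is a $W$-set. Moreover, the set of active vertices of a simplex $\sigma$ is constant on each $W_\sigma$-orbit.

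Set $Y_2:=Y(S\times Q)$. Let $E'\subset E(\hX_2')$ be the union of the lifted cubes with vertices in $S$ all of whose directions are active. It contains $E(\Delta)$. Indeed, if a point of $E(\Delta)$ lies over a cube with directions $\sigma\neq\emptyset$, then for each $v\in\sigma$ the $v$-sheet through this point contains the lift of the cube. Sending a vertex $z$ lying over $q\in Q$ to $(z,q)$ embeds $E'$ in $Y_2$ over $Y$.

Consider the cube of $Y_2$ with directions $\sigma$ at any vertex $(z,q)$. Let $\sigma'\subset\sigma$ be the set of directions active at $z$. Forgetting the other coordinates, we map this cube onto the cube of $E'$ at $z$ with directions $\sigma'$. By the previous paragraphs these maps do not depend on the vertex and agree on faces. They define a retraction $Y_2\to E'$, and we let $r$ be its composition with the projection to $\hX_2'$. No choices were made, so everything is equivariant.
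\end{proof}

\subsection{Exchanging the halves}
We cut $Y_2$ along $E(\hN)$ and replace one half by the other:
\begin{equation}\label{E:Y1}
 Y_1\ := \ \big(Y_2\setminus E(\hX_2\setminus\hN)\big)\ \cup_{E(\hN)}\ E(\hX_1).
\end{equation}
This is a compact Hausdorff space. Since $\phi_1=\phi_2$ on the collar, $E(\hN)$ has the same open neighborhood $E\big(\hN\times(-1/2,1)\big)$ in $Y_1$ and in $Y_2$. Hence, $Y_1\to Y$ is a local homeomorphism and therefore a $G$-covering.

Map $Y_2$ to $\hX$ by $\kappa_2\circ r$. Map $Y_1$ to $\hX$ by $\kappa_2\circ r$ on the first piece of \eqref{E:Y1} and by the projection on the second. Set $M_j:=\hM\times_YY_j$ and let $f_j:M_j\to Y_j\to\hX$ be the compositions.

\subsection{Proof of Theorem~\ref{T:exchange}}
(i) By Theorem~\ref{T:walls}(iii), we can orient $Y$ so that $\hat y$ and $p$ both have degree one. The first piece of \eqref{E:Y1} is mapped into $X_2$. Hence, by Theorem~\ref{T:walls}(ii), $x_0$ has exactly one preimage in $Y_1$. Near this preimage the map to $X$ is $\phi^{-1}\circ p$, so its local degree is one. Thus a component $Y_1^0$ of $Y_1$ maps to $X$ with degree one. A map of degree one is surjective on fundamental groups. So $\hM\times_YY_1^0$ is connected, and it maps to $Y_1^0$ with degree one.

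(ii) Let $\hM\times[0,1]\to S^V$ be a $G$-homotopy from $p\circ\hat y$ to a collapse map, stationary near the ends. The fiber product $(\hM\times[0,1])\times_{S^V}\hX_j'$ projects to $\hM\times[0,1]$ by a local homeomorphism. This makes it a smooth manifold with a free $G$-action. Let $\mathscr E_j$ be the quotient. The projection to $M_0$ and the map $\kappa_j$ define a map $\mathscr E_j\to Z$, which identifies the stable tangent bundle of $\mathscr E_j$ with the pull-back of $TM_0$, and hence with that of $\VV$. In the same way $M_j/G$ maps to $Z$ and defines a class in $\Omega(X;\VV)$.

The manifolds $\mathscr E_1$ and $\mathscr E_2$ share the open set lying over the collar, on which $s$ is a proper continuous function to $(-1,1)$. Their maps to $Z$ agree where $s<0$. Approximate $s$ by a smooth function, without changing it at the end $1$ of the homotopy. Choose a value close to $-1/4$ which is regular for this function and for its restriction to the boundary. The level set cuts off a compact domain $A_j\subset\mathscr E_j$ containing the part over $X_j$. Glue $A_1$ to $A_2$ along the level set, using the opposite stable isomorphism on $A_2$. We obtain a bordism in $\Omega(X;\VV)$ between $A_1^0\cup(-A_2^0)$ and $A_1^1\cup(-A_2^1)$, where the superscript indicates the end of the homotopy.

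The domain $A_j^0$ lies in $M_j/G$, and the complements of these two domains coincide together with all their structures. Gluing these complements to each other at one end of $(M_1/G\sqcup-M_2/G)\times[0,1]$ gives
\[
 [M_1/G]-[M_2/G]\ = \ \big[A_1^0\cup(-A_2^0)\big].
\]
At the end $1$ the fiber product is $\hX_j'$ itself. So $A_1^1\cup(-A_2^1)$ is diffeomorphic to $X$, and its map to $X$ is homotopic to the identity. It carries some stable isomorphism $TX\cong\VV$. Identifying $\VV$ with $TX$ by this isomorphism, we obtain \eqref{E:exchange}. \hfill$\square$

%------------------------------------------------------------
\section{Secondary invariants of hyperbolic manifolds}\label{S:applications}

We first apply the Exchange Theorem with $G=1$. Until Section~\ref{SS:structures}, $M$ is a closed connected oriented negatively curved manifold of dimension $n\ge2$ with cubulated fundamental group.

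\subsection{Maps of degree one}
Theorem~\ref{T:exchange}(i) with $M_0=M$ gives the following result.

\begin{theorem}\label{T:degree}
Let $X$ be a closed connected oriented stably parallelizable $n$-manifold. Then some connected finite covering of $M$ admits a map of degree one to $X$.
\end{theorem}

\begin{remark}
Let $T$ be a connected CW-complex. It follows that every class in the image of the stable Hurewicz map $\pi_n^s(T)\to H_n(T;\ZZ)$ is the image of the fundamental class of a connected finite covering of $M$. If $M$ is stably parallelizable, no other class can occur, so the result is sharp. Since the stable Hurewicz map is rationally onto, this is an integral refinement of the domination statement conjectured in \cite{KL}.
\end{remark}

\subsection{Framed bordism and the $\ZZ_2$-valued index}
We recall two facts. By the Barratt--Priddy--Quillen theorem, the natural map $B\Sigma_\infty\to Q_0S^0$ is a plus construction, so its homotopy fiber is acyclic, cf.\ \cite{BP} and \cite[Ch.~3]{AdamsILS}. Next, the transfer of a $d$-fold covering $M'\to M''$ defines a stable map $M''_+\to M'_+\to S^0$. This stable cohomotopy class is represented by the composition $M''\to B\Sigma_d\to Q_dS^0$, cf.\ \cite{KP} and \cite[Ch.~4]{AdamsILS}.

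\begin{theorem}\label{T:framed}
\textup{(i)} If $M$ is stably framed, then every element of $\pi_n^s$ is represented by a connected finite covering of $M$ with the lifted framing.

\textup{(ii)} If $M$ is spin and $n\equiv1,2$ modulo $8$, then $M$ has a connected finite covering $M'$ with $\alpha(M')=1$ for the lifted spin structure.
\end{theorem}

\begin{proof}
Let $x\in\pi_n^s=\pi_n(Q_0S^0)$ and let $F\to S^n$ be the homotopy pull-back of $B\Sigma_\infty\to Q_0S^0$ along $x$, cf.\ \cite{HV} for this use of the plus construction. The map $F\to S^n$ has acyclic fiber, so it induces an isomorphism in framed bordism. Hence, there is a closed framed manifold $X$ with a map to $F$ such that $X\to S^n$ has degree one. We may assume that $X$ is connected.

The image of $\pi_1(X)$ in $\Sigma_\infty$ lies in $\Sigma_d$ for all large $d$. Take $d\ge3$ divisible by twice the order of the finite group $\pi_n^s$. The fundamental group of the fiber maps onto the infinite alternating group. So, after taking connected sums with copies of $S^1\times S^{n-1}$ mapped to loops in the fiber, we may assume that $\pi_1(X)$ acts transitively on the $d$ letters.

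By Theorem~\ref{T:degree}, there is a connected finite covering $M''\to M$ with a map $M''\to X$ of degree one. This map is surjective on fundamental groups, so the induced $d$-fold covering $M'\to M''$ is connected. Its stable cohomotopy class is $d+x\circ c$, where $c:M''\to S^n$ has degree one. In framed bordism, and also in spin bordism, the transfer takes the fundamental class of $M''$ to that of $M'$. Therefore,
\begin{equation}\label{E:transfer}
 [M']\ = \ d\,[M'']\ + \ x.
\end{equation}
In case (i), $d\,[M'']=0$ by the choice of $d$. In case (ii), we take for $x$ the element $\mu_n$ of Adams, \cite[Theorem~1.2]{AdamsJ}, whose image in $KO_n=\ZZ_2$ is non-zero. By the index theorem, \cite{AS}, this means that $\alpha(x)=1$. Since $d$ is even, \eqref{E:transfer} gives $\alpha(M')=1$.
\end{proof}

\subsection{General tangential structures}\label{SS:structures}
Let $\mathscr B\to BO$ be a fibration with $\mathscr B$ connected. Let $\Omega_n^{\mathscr B}$ be the bordism group of closed $n$-manifolds with a lift of the stable tangent bundle to $\mathscr B$. The parity of the Euler characteristic is an invariant of a bordism class.

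\begin{theorem}\label{T:bordism}
Let $n\ge2$. Every class $\omega\in\Omega_n^{\mathscr B}$ of finite order and even Euler characteristic is represented by a closed, possibly disconnected, hyperbolic manifold.
\end{theorem}

We first find a representative which satisfies \eqref{E:stablyflat}.

\begin{lemma}\label{L:finiteholonomy}
The class $\omega$ contains a manifold $X$ whose tangent bundle is stably isomorphic to $\hX\times_G\RR^n$, where $\hX\to X$ is a principal $G$-bundle and $G\subset O(n)$ is a finite group of matrices with totally real algebraic entries.
\end{lemma}

\begin{proof}
For a subgroup $H\subset O(n)$ let $\mathscr B_H$ be the pull-back of $\mathscr B$ to $BH$. Write $\Omega_H:=\Omega(\mathscr B_H;\gamma)$, where $\gamma$ is the tautological bundle of rank $n$. By the cofiber sequence of \cite[\S\S3,\,5]{GMTW}, the map $\Omega_{O(n)}\to\Omega_n^{\mathscr B}$ is onto and its kernel is generated by the sphere $S^n$, which has order at most two for odd $n$. For even $n$, we add a multiple of the sphere to obtain a lift of $\omega$ with Euler number zero. A non-zero multiple of this lift is a multiple of the sphere with Euler number zero, and hence vanishes. In both cases $\omega$ has a lift of finite order.

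Let $\NN\subset O(n)$ be the normalizer of the standard maximal torus, whose rank we denote by $r$. It equals $O(2)\wr\Sigma_r$, times $O(1)$ if $n$ is odd. The fiber of $\mathscr B_\NN\to\mathscr B_{O(n)}$ has Euler characteristic one. Hence, the Becker--Gottlieb transfer of Thom spectra, \cite{BG}, followed by the projection, is a homology equivalence and therefore an equivalence. So $\omega$ lifts to an element of finite order of $\Omega_\NN$.

Let $G_\infty\subset\NN$ be the discrete group obtained by replacing $O(2)$ with the group generated by a coordinate reflection and the rotations of finite order. The homotopy fiber of $\mathscr B_{G_\infty}\to\mathscr B_\NN$ is $K(\QQ^r,1)$, which is acyclic modulo every prime. Thus the homotopy groups of the cofiber of the map of Thom spectra are rational vector spaces, and every element of finite order of $\Omega_\NN$ lifts to $\Omega_{G_\infty}$. Finally, $G_\infty$ is an increasing union of finite groups with totally real entries, and the lift comes from one of them.
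\end{proof}

\subsection{Proof of Theorem~\ref{T:bordism}}
Let $X$ and $G$ be as in Lemma~\ref{L:finiteholonomy}. It is enough to treat each component of $X$, so we assume that $X$ is connected. Let $\mathbb K\ne\QQ$ be a totally real number field containing the entries of $G$. Choose $a\in\mathbb K$ which is positive and whose images under the other embeddings are negative. Let $\Gamma$ be the group of isometries of $\HH^n$ defined by the form $x_1^2+\dots+x_n^2-ax_0^2$ and a $G$-invariant lattice in $\mathbb K^{n+1}$ over the ring of integers. It is a cocompact arithmetic group of simplest type containing $G$, and it is cubulated by \cite{BW}. So we are in the setting of Section~\ref{SS:setting} with $V=\RR^n$.

We claim that the hypothesis of Theorem~\ref{T:exchange}(ii) holds if $\Gamma_0$ is small enough. This is an equivariant version of the virtual stable parallelizability of \cite{Sullivan}. The manifold $Z$ fibers over $X$ with fiber $M_0$, and $o$ defines a section. The class $\zeta=[TM_0]-[\VV]\in KO(Z)$ vanishes on this section. Its rational Pontryagin classes vanish, as one sees on the finite covering $M_0\times\hX$. So $m\zeta=0$ for some $m\ge1$, and $\zeta$ is the Bockstein of a class in $KO^{-1}(Z;\ZZ_m)$.

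The group $\Gamma_0$ is good in the sense of Serre, \cite{MZ}. In particular, every cohomology class of positive degree with finite coefficients dies on a subgroup of finite index. By the Serre spectral sequence, the direct limit of $H^*(Z;A)$ over all choices of $\Gamma_0$ is $H^*(X;A)$ for every finite abelian group $A$. By the Atiyah--Hirzebruch spectral sequence, the same holds for $KO^*(\,\cdot\,;\ZZ_m)$. Hence, after decreasing $\Gamma_0$, the class $\zeta$ is pulled back from $X$. Since it vanishes on the section, it is zero. This proves the claim.

The $\mathscr B$-structure of $X$ defines a homomorphism $\Omega(X;TX)\to\Omega_n^{\mathscr B}$. By \eqref{E:exchange}, the class of $X$ is represented by the hyperbolic manifold $(M_1/G)\sqcup(-M_2/G)$. \hfill$\square$

\medskip
A spin or string bordism class has finite order exactly when its Pontryagin numbers vanish, and they do vanish for a hyperbolic manifold. Such a class has zero signature, and hence even Euler characteristic. We arrive at the following consequence of Theorem~\ref{T:bordism}.

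\begin{corollary}\label{C:spin}
A spin or string bordism class of dimension $n\ge2$ contains a closed, possibly disconnected, hyperbolic manifold if and only if it has finite order.
\end{corollary}

%------------------------------------------------------------
\end{document}
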